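# A spectral approach to exponentially small radiation: Klein–Gordon breathers in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sine-Gordon equation on the line has a family of breathers that emerges from the zero solution. We prove that in dimensions two and three no Klein–Gordon equation with an odd real-analytic nonlinearity has such a family: the frequencies of small radial breathers are isolated. There is no genericity assumption, and no Stokes constant is assumed to be nonzero. In particular, the small-amplitude oscillon expansion always diverges. The proof continues the radiation amplitude of the third harmonic to complex frequencies, where it has logarithmic branch points whose coefficients cannot vanish identically.

## 1. Introduction

We study time-periodic solutions of finite energy, called breathers, of

$$u_{tt}-\Delta u+g(u)=0,\qquad x\in\mathbb R^d. \tag{1.1}$$

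Throughout, $g$ is odd and real-analytic near $0$, with $g'(0)=1$. For $d=1$ and $g=\sin$ there is the family

$$u=4\arctan\frac{\epsilon\cos\omega t}{\omega\cosh\epsilon x},\qquad \omega=\sqrt{1-\epsilon^2}.$$

For $d=2,3$ one observes long-lived, nearly periodic lumps, known as pulsons or oscillons [3, 7]. Small ones are described by the scaling

$$u=\epsilon U(\rho,\tau),\qquad \rho=\epsilon|x|,\qquad \tau=\omega t,\qquad \lambda=\epsilon^{-1},$$

which turns (1.1) into

$$-\Delta U+(\lambda^2-1)U_{\tau\tau}+\lambda^2U=F(U):=\frac{\epsilon U-g(\epsilon U)}{\epsilon^3}=\sum_{j\ge3\text{ odd}}c_j\epsilon^{j-3}U^j. \tag{1.2}$$

If $g'''(0)<0$, we rescale $u$ so that $c_3=4/3$. The $n$th harmonic in $\tau$ satisfies

$$(-\Delta-k_n^2)U_n=F_n(U),\qquad k_n^2=(n^2-1)\lambda^2-n^2. \tag{1.3}$$

Formal solutions in powers of $\epsilon^2$ are constructed in [5]. Their leading term is $Q(\rho)\cos\tau$, where

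$$-\Delta Q+Q=Q^3. \tag{1.4}$$

The harmonics $n\ge3$ lie in the continuous spectrum, so one expects radiation beyond all orders in $\epsilon$. We ask whether a special choice of $g$ can cancel this radiation along a whole family, as the sine does for $d=1$.

We first recall what is known. For $d=1$, Segur and Kruskal [14] computed the radiation by matched asymptotics. Birnir, McKean and Weinstein [2] and Denzler [4] proved rigidity of the sine-Gordon family under perturbations. Gomide, Guardia, Seara and Zeng [8] excluded small single-bump breathers when a Stokes constant depending on $g$ is nonzero, which holds generically.

For $d=2,3$, the radiation was computed in [6] by formal and numerical methods, for particular potentials. Mandel [12] characterized the sine-Gordon breather, in any dimension, within the class of quasimonochromatic solutions. Scheider [13] constructed radial time-periodic solutions in $\mathbb R^3$ that decay too slowly to have finite energy. None of these results decides the question above.

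### 1.1. Main results

Let $M>0$ and $T=2\pi/\omega$. A *breather of size $M$* with parameter $\epsilon$ is a nonzero, real, radial, $T$-periodic weak solution of (1.1) such that

$$\sup|u|\le M\epsilon,\qquad \int_0^T\!\!\int_{\mathbb R^d}\big(u_t^2+|\nabla u|^2+u^2\big)\,dx\,dt\le M^2\epsilon^{2-d}. \tag{1.5}$$

These are the amplitude and energy scales of small oscillons. We assume no symmetry in time, no rate of decay, and no closeness to a given profile. Let $\mathcal E_M$ be the set of $\epsilon$ for which such a breather exists.

**Theorem 1.1.** *Let $d\in\{2,3\}$ and let $g$ be odd and real-analytic near $0$, with $g'(0)=1$. For every $M>0$ there is an $\epsilon_0>0$ such that $\mathcal E_M$ has no accumulation point in $(0,\epsilon_0)$. If $g'''(0)\ge0$, then $\epsilon_0$ can be chosen so that $\mathcal E_M\cap(0,\epsilon_0)$ is empty.*

Thus no branch of such breathers, however short, exists near the zero solution. The expansion of [5] is generally regarded as only asymptotic. The theorem shows that there is no exceptional $g$.

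**Corollary 1.2.** *Let $d$ and $g$ be as above. A formal solution $\sum_{i\ge0}\epsilon^{2i}U^{(i)}$ of (1.2), with real radial coefficients and $U^{(0)}\neq0$, has radius of convergence zero in $(L^\infty\cap H^1)(\mathbb R^d\times\mathbb T)$.*

Indeed, the sum of a convergent series would give a breather of a fixed size for every small $\epsilon$.

**Remark 1.3.** The theorem does not exclude isolated breathers, or a sequence of them with $\epsilon\to0$. We do not treat nonlinearities that are not odd, nonradial solutions, or scalings other than (1.5).

### 1.2. A summary of our approach

We let $\lambda$ be complex and construct two holomorphic families. The first lives on a strip around the real axis. It contains every breather, and it solves (1.2) when a sequence of functions $\theta_n$ vanishes. The second lives on an upper half-plane and consists of decaying solutions.

If breathers accumulate, the two families agree on the overlap of their domains. The radiation amplitude $\Theta$ of the third harmonic then vanishes identically.

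We contradict this on the imaginary $\lambda$-axis. There the third harmonic has a real decay rate $\nu_3$. Whenever $\nu_3$ equals an odd integer $m$, it resonates with the $m$th power of the tail $e^{-\rho}$ of the first harmonic. At such a *threshold*, $\Theta$ has a logarithmic singularity. Its coefficient involves a function $D_m(\lambda)$ that depends on only finitely many $c_j$. As $\lambda\to i\infty$ with $m$ fixed, $D_m$ is dominated by terms that contain only $c_3$ and all have the same sign. Hence $D_m\not\equiv0$, whatever the other coefficients are.

### 1.3. Discussion

The use of singularities in a complexified breather parameter goes back to the first-order analysis of Denzler [4], see also [2]. Series in decaying exponentials were used for breathers by Kichenassamy [9]. For $d=1$ the thresholds are poles. Each residue is a single number, and it can vanish. For $d\ge2$ we obtain instead a function that can be continued to a regime where it is computable.

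This difference is analogous to the theorem of Aks [1] that scattering implies particle production in more than one space dimension. Our expansion of the tails is the Källén–Lehmann representation [11], applied to a classical field. Compactness results related to Proposition 4.1 are known for $d=1$, see [8, 10].

Unlike [6, 8, 14], we never use the complex singularities of $Q$. We also need neither uniqueness nor nondegeneracy of the solutions of (1.4).

### 1.4. Overview

Section 2 treats (1.4), and Section 3 constructs the two families. Section 4 shows that all small breathers belong to the first one. Section 5 computes the singularity of $\Theta$ and concludes. The appendix derives a product formula.

## 2. The $\epsilon=0$-system: The bound states

All functions of $x$ are radial. We write $b=(d-1)/2$ and $\langle f,f'\rangle=\int_{\mathbb R^d}ff'\,dx$, without complex conjugation.

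### 2.1. Green's functions

Put

$$J(z)=J_0(z),\quad h_k(\rho)=\tfrac i4H^{(1)}_0(k\rho)\quad(d=2),\qquad J(z)=\frac{\sin z}{z},\quad h_k(\rho)=\frac{e^{ik\rho}}{4\pi\rho}\quad(d=3).$$

The standard Bessel estimates give, for $-\pi/4\le\arg k\le\pi$,

$$|J(z)|\le C(1+|z|)^{-b}e^{|\operatorname{Im}z|},\qquad |h_k(\rho)|\le C|k|^{b-1}\rho^{-b}e^{-\rho\operatorname{Im}k}. \tag{2.1}$$

With $\rho_<=\min(\rho,|x|)$ and $\rho_>=\max(\rho,|x|)$, define

$$R_kf(\rho)=\int J(k\rho_<)h_k(\rho_>)f\,dx,\qquad \theta_k(f)=\int J(k|x|)f\,dx,$$

$$V_kf(\rho)=R_kf(\rho)-\theta_k(f)h_k(\rho)=\int_{|x|>\rho}\big(J(k\rho)h_k(|x|)-h_k(\rho)J(k|x|)\big)f\,dx.$$

Thus $R_k$ is convolution with the outgoing fundamental solution of $-\Delta-k^2$, and $V_k$ solves the same equation from infinity. Kernels are always taken with respect to $d\rho'$, where $\rho'=|x|$. Set

$$B_k(\rho,\rho')=|k|^{b-1}(1+|k|\rho)^{-b}\rho'^{\,b}\le|k|^{-1}(\rho'/\rho)^b.$$

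**Lemma 2.1.** *For $\operatorname{Im}k\ge0$, the kernel of $R_k$ is bounded by $CB_ke^{-|\rho-\rho'|\operatorname{Im}k}$. For $-\pi/4\le\arg k\le\pi$, the kernel of $V_k$ is bounded by $C|k|^{-1}(\rho'/\rho)^be^{(\rho'-\rho)|\operatorname{Im}k|}$.*

*Proof.* The first bound follows from (2.1), using for $\rho'<\rho$ that $t/(1+|k|t)$ increases with $t$. The second follows from (2.1) when $\operatorname{Im}k\ge0$. The kernel of $V_k$ is the Cauchy kernel of the radial equation, so it is even in $k$. This covers $\operatorname{Im}k<0$. ∎

For real $\nu>0$ we write $G_\nu=h_{i\nu}>0$. The function $e^{\nu\rho}G_\nu(\rho)$ decreases in $\rho$.

### 2.2. A reduction to one parameter

A *bound state* is a nonzero real radial $H^1$-solution $Q$ of (1.4). It is smooth, it is $O(e^{-\rho})$, and it is determined by $Q(0)$. Moreover

$$A_Q:=\theta_i(Q^3)\ne0. \tag{2.2}$$

Otherwise $Q=V_iQ^3$, and this Volterra equation forces $Q=0$ for large $\rho$.

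The radial kernel of $-\Delta+1-3Q^2$ has dimension at most one. Let $\varphi$ be a real $L^2$-normalized generator, or $\varphi=0$ if the kernel is trivial. The radial kernel of $-\Delta+1-Q^2$ is spanned by $Q$. Therefore

$$L=-\Delta+1-3Q^2+\langle\cdot,\varphi\rangle\varphi,\qquad L'=-\Delta+1-Q^2+\langle\cdot,Q\rangle Q$$

are injective on radial $H^2$-functions.

**Lemma 2.2.** *Let $0<\gamma\le1/2$. The inverses of $L$ and $L'$ exist and satisfy*

$$\sup e^{\gamma\rho}|L^{-1}f|\le C\sup\min(1,\rho)e^{\gamma\rho}|f|,\qquad \sup\rho^b|L^{-1}f|\le C\int_0^\infty\rho^b|f|\,d\rho,$$

*and likewise for $L'$.*

*Proof.* By Lemma 2.1 both bounds hold for $R_i=(-\Delta+1)^{-1}$. The operator $R_iL$ is the identity plus a compact operator on each of $e^{-\gamma\rho}L^\infty$ and $\rho^{-b}L^\infty$. Elements of its kernel are smooth and decay exponentially, so they vanish. The Fredholm alternative applies, and the same argument works for $L'$. ∎

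For small $\alpha\in\mathbb C$, the equation

$$Lv=3Qv^2+v^3+\alpha\varphi$$

has a unique small solution $v_\alpha$ in radial $H^2$. It is holomorphic in $\alpha$, also as an element of $e^{-\rho/2}L^\infty$. Put

$$\beta_0(\alpha)=\langle v_\alpha,\varphi\rangle-\alpha.$$

The bound states near $Q$ in $H^2$ are the functions $Q+v_\alpha$ with $\alpha$ real and $\beta_0(\alpha)=0$.

**Lemma 2.3.** *For every bound state, $\beta_0\not\equiv0$. Each bounded subset of $H^1$ contains finitely many bound states.*

*Proof.* An $H^1$-bounded set of bound states is bounded in $H^2$ and bounded away from $0$. By the radial compactness lemma of Strauss [15] and the equation, it is relatively compact in $H^2$. So it suffices to show that all bound states are isolated, which is equivalent to $\beta_0\not\equiv0$.

Suppose not. Among the non-isolated bound states with a given $H^1$-norm, choose $Q$ with $Q(0)$ maximal. For this $Q$ we have $\beta_0\equiv0$ and $\varphi\neq0$. Hence $Q+v_\alpha$, with $\alpha$ real, is a curve of non-isolated bound states with tangent $\varphi$.

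The action functional of (1.4) is constant along this curve, and it equals $\frac14\|\cdot\|_{H^1}^2$ on solutions. So the $H^1$-norm is constant. Since $\varphi(0)\ne0$, the value $Q(0)$ is not maximal, a contradiction. ∎

## 3. The perturbed system: Two holomorphic families

In this section and in Section 5 we fix a bound state $Q$ and take $c_3=4/3$. For $\lambda_0$ large, put

$$\Omega^\flat=\{\operatorname{Re}\lambda>\lambda_0,\ |\operatorname{Im}\lambda|<\tfrac14\},\qquad \Omega^\sharp=\{|\lambda|>\lambda_0,\ \operatorname{Im}\lambda>\tfrac16\}.$$

For $n\ge2$ we choose the branch

$$k_n=\lambda\sqrt{n^2-1-n^2\lambda^{-2}}=\sqrt{n^2-1}\,\lambda+O(n/|\lambda|).$$

Then $|k_n|\ge\max(n,|\lambda|)$, and

$$|\operatorname{Im}k_n|\le\tfrac n3\ \text{ on }\Omega^\flat,\qquad \operatorname{Im}k_n\ge\max\big(\tfrac{3n}{20},\operatorname{Im}k_3\big)\ \text{ on }\Omega^\sharp\text{ for }n\ge3. \tag{3.1}$$

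On $\Omega^\sharp$ let $R_n^\sharp=R_{k_n}$. On $\Omega^\flat$ let

$$R^\flat_nf=R_{k_n}f\ \text{ for }\rho\le1/n,\qquad R_n^\flat f=V_{k_n}f\ \text{ for }\rho>1/n.$$

Note that $R^\flat_nf=R_{k_n}f$ whenever $\theta_{k_n}(f)=0$. For $\rho\le1/n$ we have $\rho|\operatorname{Im}k_n|\le1$, and for $\rho>1/n$ we have $|k_n|\rho\ge1$. So by (2.1) and Lemma 2.1, the kernel of $R_n^\flat$ is bounded by

$$CB_{k_n}e^{(\rho'-\rho)|\operatorname{Im}k_n|}\,\mathbf 1_{\rho'>\rho-1/n}. \tag{3.2}$$

We work with series $U=\sum_{n\text{ odd}}U_n(\rho)\cos n\tau$. Let $\gamma_n=n/2$ in case $\flat$ and $\gamma_n=2/5$ in case $\sharp$. Define

$$w(\rho)=\min(1,\rho+|\epsilon|)^{1/3},\qquad \|U\|_q=\sum_n\sup_\rho w^qe^{\gamma_n\rho}|U_n|,\quad q=1,3.$$

Since $w\ge|\epsilon|^{1/3}$, a product of an odd number $j\ge3$ of factors satisfies

$$\|U^1\cdots U^j\|_3\le|\epsilon|^{-(j-3)/3}\prod_i\|U^i\|_1. \tag{3.3}$$

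Hence on $\|\cdot\|_1$-bounded sets, the map $F(U)-\frac43U^3$ and its derivative are $O(|\epsilon|^{4/3})$ in $\|\cdot\|_3$.

**Lemma 3.1.** *In both cases, uniformly in $\lambda$ and in odd $n\ge3$,*

$$\sup we^{\gamma_n\rho}|R^{\flat/\sharp}_nf|\le C|\epsilon|^{1/3}\sup w^3e^{\gamma_n\rho}|f|.$$

*Proof.* By Lemma 2.1, (3.1) and (3.2), the kernel multiplied by $e^{\gamma_n(\rho-\rho')}$ is at most $CB_{k_n}e^{-|\rho-\rho'|/20}$. Since $w^{-3}\le1+1/\rho'$ and $b>0$, the operator norm is at most

$$C\sup_\rho\,w(\rho)\,|k_n|^{b-1}(1+|k_n|\rho)^{-b}(1+\rho)^b.$$

For $\rho\ge1$ this expression is $O(|k_n|^{-1})$. For $\rho\le1$, use $w^3\le|\epsilon|(1+|k_n|\rho)$ and $\frac13<b\le1$. ∎

Write $U=(Q+v)\cos\tau+U^\perp$ and consider the system

$$v=L^{-1}\big(F_1(U)-Q^3-3Q^2v+\alpha\varphi\big),\qquad U_n=R^{\flat/\sharp}_nF_n(U)\quad(n\ge3). \tag{3.4}$$

The first equation is the case $n=1$ of (1.3) when $\langle v,\varphi\rangle=\alpha$.

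**Proposition 3.2.** *There are constants $K,\delta,\lambda_0$ and a disc $\mathbb B$ centred at $0$ with the following property. For $\alpha$ near $\overline{\mathbb B}$ and $\lambda\in\Omega^{\flat/\sharp}$, the system (3.4) has a unique solution $U^{\flat/\sharp}(\alpha,\lambda)$ with $\|v\cos\tau\|_1+K\|U^\perp\|_1\le\delta$. It is holomorphic in $(\alpha,\lambda)$, and*

$$\|U^{\flat/\sharp}-(Q+v_\alpha)\cos\tau\|_1\le C|\epsilon|^{1/3}. \tag{3.5}$$

*Proof.* The first harmonic of $\frac43(U_1\cos\tau)^3$ is $U_1^3$. By Lemma 2.2 and (3.3), the first component of (3.4) has Lipschitz constant $O(\delta+|\epsilon|^{4/3})$ in $v$ and $O(1)$ in $U^\perp$. By Lemma 3.1, the other components have size and Lipschitz constant $O(|\epsilon|^{1/3})$.

Choose $K$ large, then $\delta$ small, then $\mathbb B$ small, and finally $\lambda_0$ large, with the same choices in both cases. We obtain a contraction of the ball. The Picard iterates are holomorphic for each $\rho$ and converge locally uniformly. The function $(Q+v_\alpha)\cos\tau$ solves (3.4) up to $O(|\epsilon|^{1/3})$, which gives (3.5). ∎

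Define the holomorphic functions

$$\beta^{\flat/\sharp}(\alpha,\lambda)=\langle U_1^{\flat/\sharp}-Q,\varphi\rangle-\alpha,\qquad \theta_n(\alpha,\lambda)=\theta_{k_n}\big(F_n(U^\flat)\big),\qquad A(\alpha,\lambda)=\theta_i\big(F_1(U^\sharp)\big).$$

The last integral converges because $F(U^\sharp)=O(e^{-6\rho/5})$. By (3.5),

$$\beta^{\flat/\sharp}=\beta_0+O(|\epsilon|^{1/3}),\qquad A=A_Q+O(|\alpha|+|\epsilon|^{1/3}).$$

Let $r\ge1$ be the order of the zero of $\beta_0$ at $0$, which is finite by Lemma 2.3. Shrink $\mathbb B$ and increase $\lambda_0$. By (2.2) and Rouché's theorem we may then assume:

$$A\neq0,\ \text{ and }\ \beta^{\flat/\sharp}(\cdot,\lambda)\text{ has exactly }r\text{ zeros in }\mathbb B,\text{ all in }\tfrac12\mathbb B. \tag{3.6}$$

**Lemma 3.3.** *If $\lambda\in\Omega^\flat\cap\Omega^\sharp$ and $\theta_n(\alpha,\lambda)=0$ for all odd $n\ge3$, then $U^\flat(\alpha,\lambda)=U^\sharp(\alpha,\lambda)$.*

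*Proof.* In this case $U^\flat$ solves the $\sharp$-version of (3.4). It lies in the $\sharp$-ball because $n/2\ge2/5$. ∎

## 4. The real system: Identification of the breathers

**Proposition 4.1.** *Given $M$, there are $\epsilon_0>0$ and finitely many bound states such that the following holds. Every breather of size $M$ with $\epsilon<\epsilon_0$ equals, after a time translation, $U^\flat(\alpha,\lambda)$ for one of these bound states and some $\alpha\in\mathbb B$. Moreover*

$$\beta^\flat(\alpha,\lambda)=0,\qquad\theta_n(\alpha,\lambda)=0\quad\text{for all odd }n\ge3. \tag{4.1}$$

*If $c_3\le0$, there are no such breathers.*

*Proof.* Take any sequence of breathers $U$ of size $M$ with $\epsilon\to0$. By Lemma 2.3, it suffices to prove the conclusion along a subsequence, with $\|Q\|_{H^1}$ bounded in terms of $M$. Constants may depend on $M$. Write

$$U=U^c\cos\tau+U^s\sin\tau+U^\perp,$$

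where $U^\perp$ now contains all harmonics $n\neq1$, both cosines and sines. Put

$$U_*(\rho)=\sup_\tau|U|,\qquad [Z]=\sup_\rho\rho^b\|Z(\rho,\cdot)\|_{L^2(\mathbb T)}.$$

*Step 1: Integral equations.* By (1.5), $U_*\le M$, and $U$ and $U_\tau$ are bounded in $L^2(\mathbb R^d\times\mathbb T)$. The Sobolev inequality in $\tau$ gives $\int_0^\infty U_*^2\,d\rho\le C$. Also $[U]<\infty$, because $U$ is bounded, radial and in $H^1$. Since $|F(U)|\le CU_*^2|U|$,

$$\int_0^\infty\rho^b\|F(U)\|_{L^2(\mathbb T)}\,d\rho\le C[U].$$

For $n\ge2$ the number $k_n$ is real. The function $U_n-R_{k_n}F_n$ is a regular radial solution of the homogeneous equation. Hence, for some constant $c$,

$$U_n=cJ(k_n\rho)+\theta_{k_n}(F_n)h_{k_n}+o(\rho^{-b})\qquad\text{as }\rho\to\infty.$$

Since $U_n\in L^2$, both coefficients vanish. Thus $\theta_{k_n}(F_n)=0$ and $U_n=R^\flat_nF_n$. For $n=0$ we have $U_0=R_0^\flat F_0$, where we set $R_0^\flat=R_{i\lambda}$.

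All these kernels are bounded by $C\epsilon(\rho'/\rho)^b$. By the inequalities of Minkowski and Parseval,

$$[R^\flat f^\perp]\le C\epsilon\int_0^\infty\rho^b\|f\|_{L^2(\mathbb T)}\,d\rho. \tag{4.2}$$

By (1.3), $U^c$ and $U^s$ are bounded in $H^2$. Hence $[U]\le C+[U^\perp]\le C+C\epsilon[U]$, and therefore $[U^\perp]\le C\epsilon$.

*Step 2: The limit.* Along a subsequence, $U^c+iU^s$ converges weakly in $H^2$ and locally uniformly to some $\psi$. Also $U^\perp\to0$ for each $\rho>0$. Moreover $\int_R^\infty\|U\|^2_{L^2(\mathbb T)}d\rho\le CR^{-2b}$. So the convergence of $U$ holds in $L^2(d\rho\,d\tau)$, and

$$-\Delta\psi+\psi=\tfrac34c_3|\psi|^2\psi.$$

If $c_3\le0$, then $\psi=0$. In general $\psi$ is determined by $\psi(0)$. So $\psi$ is a unimodular constant times a real function $Q$, which is either zero or a bound state with $\|Q\|_{H^1}\le C$.

If $Q\ne0$, translate time so that $U\to Q\cos\tau$ and $\langle U^s,Q\rangle=0$. Put $\alpha=\langle U^c-Q,\varphi\rangle$, which tends to $0$, and $W=U^\flat(\alpha,\lambda)$. By (3.5), $W$ is uniformly $O(e^{-\rho/2})$, and $\sup_\tau|W-Q\cos\tau|\to0$ in $L^2(d\rho)$. If $Q=0$, put $W=0$ and $L=L'=-\Delta+1$.

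*Step 3: Uniqueness.* Let $Z=U-W$, so that $[Z]<\infty$. Write

$$F(U)-F(W)=PZ,\qquad P=\int_0^1F'(W+tZ)\,dt,\qquad P_0=3c_3Q^2\cos^2\tau.$$

By Step 2 and the Cauchy–Schwarz inequality,

$$\int_0^\infty\sup_\tau|P|\,d\rho\le C,\qquad\int_0^\infty\|P-P_0\|_{L^2(\mathbb T)}\,d\rho\to0.$$

Both $U$ and $W$ satisfy (3.4), and they satisfy the corresponding integral equations for the remaining harmonics. Thus $Z^\perp=R^\flat(PZ)^\perp$, and (4.2) gives $[Z^\perp]\le C\epsilon[Z]$.

The first harmonic of $P_0(Z-Z^\perp)$ is $3Q^2Z^c\cos\tau+Q^2Z^s\sin\tau$. Therefore $LZ^c$ and $L'Z^s$ are the two components of the first harmonic of $(P-P_0)Z+P_0Z^\perp$. Lemma 2.2 yields $[Z-Z^\perp]=o(1)[Z]$.

Hence $Z=0$ for small $\epsilon$. Since $U\ne0$, this excludes $Q=0$. Finally, (4.1) follows from Step 1 and the definition of $\alpha$. ∎

## 5. A spectral approach to the radiation

From now on $\lambda\in\Omega^\sharp$. Put $\nu_1=1$ and $\nu_n=-ik_n$ for $n\ge3$, so that (1.3) reads

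$$(-\Delta+\nu_n^2)U_n=F_n.$$

For $\lambda=i\ell$ we have $\nu_n=\sqrt{n^2+(n^2-1)\ell^2}$.

### 5.1. The spectral densities

For a measure $\sigma$ on $[1,\infty)$, write $G[\sigma]=\int G_\nu\,d\sigma(\nu)$. By Appendix A,

$$G_aG_{a'}=\int_{a+a'}^\infty p(a,a',\nu)\,G_\nu\,d\nu, \tag{5.1}$$

where

$$p=\frac1{4\pi}\quad(d=3),\qquad p=\frac{\nu}{\pi\sqrt{(\nu^2-(a+a')^2)(\nu^2-(a-a')^2)}}\quad(d=2).$$

This defines a bilinear product of measures with $G[\sigma]G[\sigma']=G[\sigma\star\sigma']$. It preserves positivity. Longer products are formed from left to right.

We define measures with values in cosine polynomials of $\tau$. Start from $\sigma^{(1)}=\delta_1\cos\tau$, and for odd $m\ge3$ put

$$S^{(m)}=\sum_jc_j\epsilon^{j-3}\sum_{m_1+\dots+m_j=m}\sigma^{(m_1)}\star\dots\star\sigma^{(m_j)},\qquad \sigma_n^{(m)}=\frac{S_n^{(m)}}{\nu_n^2-\nu^2}. \tag{5.2}$$

Both measures are supported in $\nu\ge m$. By (3.1), no denominator vanishes for $3\le\nu<\operatorname{Re}\nu_3$. So $\sigma^{(m)}$ is defined for $\nu<\operatorname{Re}\nu_3$. Each product has at least three factors, so $S^{(m)}$ is defined for $\nu<\operatorname{Re}\nu_3+2$.

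**Lemma 5.1.** *For odd $m\ge3$, $S_n^{(m)}=\mathbf 1_{\nu\ge m}\,s_n^{(m)}(\nu,\lambda)\,d\nu$, where $s_n^{(m)}$ is holomorphic near the set $\{m\le\nu<\operatorname{Re}\nu_3(\lambda)+2\}$.*

*Proof.* Let $e(m)=m-2$ if $d=3$, and $e(m)=(m-3)/2$ if $d=2$. We claim that each partial product in (5.2) of total order $m\ge2$ has a density equal to $(\nu-m)^{e(m)}$ times a holomorphic function.

In a product of factors of orders $m_1$ and $m_2$, substitute

$$a=m_1+(\nu-m)y,\qquad a'=m_2+(\nu-m)y'.$$

A factor $\delta_1$ simply removes one integration. For $d=2$, the kernel $p$ is $(\nu-m)^{-1/2}(1-y-y')^{-1/2}$ times a holomorphic function, because $\nu^2-(a-a')^2\ge4$. In both dimensions we get $(\nu-m)^{e(m)}$ times the integral of a holomorphic function against a fixed integrable weight on a simplex.

Division by $\nu_n^2-\nu^2$ preserves this form, so the claim follows by induction. For odd $m\ge3$, the exponent $e(m)$ is a nonnegative integer. ∎

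Fix an odd $m$ so large that the point $\lambda_m=i\ell_m$ with $\nu_3(\lambda_m)=m$ lies in $\Omega^\sharp$. By Lemma 5.1,

$$D_m(\lambda):=s_3^{(m)}(\nu_3(\lambda),\lambda)$$

is holomorphic near the half-line $\{i\ell:\ell\ge\ell_m\}$.

**Lemma 5.2.** *$D_m(i\ell)\ne0$ for all large $\ell$. In particular, $D_m$ does not vanish identically near $\lambda_m$.*

*Proof.* Put $N=\nu_3(i\ell)$, so that $|\epsilon|\asymp1/N$. Constants may depend on $m$ and $g$, but not on $N$.

Expanding (5.2) writes $D_m$ as a finite sum over rooted trees with $m$ leaves, each leaf carrying $\delta_1$. A vertex with $j$ incoming edges forms a $\star$-product, multiplied by $c_j\epsilon^{j-3}$ and by a constant coming from a product of cosines. An inner edge carries an odd harmonic $n$ and the factor $(\nu_n^2-\nu^2)^{-1}$. The density at the root is evaluated at $\nu=N$.

Call a tree *principal* if all its vertices are cubic and all its inner edges have $n=1$. Such a tree has $(m-3)/2$ inner edges, each with the negative factor $(1-\nu^2)^{-1}$, and all its other factors are positive. So all principal trees have the same sign.

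One principal tree is the *comb*, in which the last two factors at every vertex are leaves. It suffices to show that every non-principal tree is negligible compared with the comb.

*The case $d=3$.* A $j$-fold product has density

$$\frac{(4\pi)^{1-j}}{(j-2)!}\int\Big(\nu-\sum a_i\Big)_+^{j-2}\prod d\sigma_i(a_i).$$

Put $|||\sigma|||=\int_{[1,N)}(1-a/N)\,d|\sigma|(a)$. For $\nu\le N$ we have $(\nu-\sum a_i)_+\le\nu\prod(1-a_i/N)_+$. So the density produced at a vertex is at most

$$C\nu(\nu/N)^{j-3}\prod|||\sigma_i|||.$$

Now apply the factor of the outgoing edge and take the norm. If $n=1$ and $j=3$, we obtain $C\log N\prod|||\sigma_i|||$. If $n=1$ and $j\ge5$, there is no logarithm. If $n\ge3$, there is none either, since $\nu_n\ge N$ and

$$\int_0^N\frac{(1-\nu/N)\,\nu}{N^2-\nu^2}\,d\nu\le1.$$

A non-principal tree has at most $(m-5)/2$ inner edges of the first kind. It therefore contributes $O(N\log^{(m-5)/2}N)$.

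Let $q_0=\delta_1,q_1,\dots$ be the absolute values of the successive measures along the comb. For $\nu\ge8$, the density of $q_{i+1}$ is at least $c\nu^{-1}q_i([1,\nu/2])$. By induction, $q_i([1,\nu])\ge c\log^i\nu$ for large $\nu$. So the comb contributes at least $cN\log^{(m-3)/2}N$ in absolute value.

*The case $d=2$.* For $a,a'\ge1$ and $t=\nu-a-a'>0$,

$$\frac1{\pi\nu}\le p(a,a',\nu)\le\kappa(t):=\frac1{\pi\sqrt{t(t+2)}}.$$

A $j$-fold product is therefore dominated by the ordinary convolution of the $|\sigma_i|$ with $j-1\ge2$ copies of $\kappa$. Here $(\kappa*\kappa)(t)\le C\log(2+t)/(1+t)$.

On $[0,N]$, a bound of the form $C\log^CN/(1+\nu)$ is preserved, with new constants, under convolution with $\delta_1$, with $\kappa$, or with another such density. An edge with $n=1$ has a factor of modulus at most $1$. An edge with $n\ge3$ is used only for $\nu\le N-2$, where its factor is at most $1/(2N)$. A vertex with $j\ge5$ contributes a factor $O(N^{-2})$. So a non-principal tree contributes $O(N^{-2}\log^CN)$.

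The measures along the comb are nonzero and independent of $N$. By the lower bound on $p$, the comb contributes at least $c/N$ in absolute value. ∎

### 5.2. The tail of the second family

Put

$$\sigma=\sum_{i\text{ odd}}A^i\sigma^{(i)},\qquad S=\sum_{i\ge3\text{ odd}}A^iS^{(i)},\qquad A=A(\alpha,\lambda).$$

These sums are finite on bounded sets of $\nu$. The subscript $\le\Lambda$ denotes restriction to $\nu\le\Lambda$. We write $f=O_\Lambda$ if $\sum_n\sup_{\rho\ge1}e^{\Lambda\rho}|f_n|$ is locally bounded in $(\alpha,\lambda)$.

**Lemma 5.3.** *Let $\frac25\le\Lambda<\operatorname{Re}\nu_3$ with $\Lambda\ne1$, and let $\Lambda'=\Lambda+2\min(\Lambda,1)$. Then*

$$U^\sharp=G[\sigma_{\le\Lambda}]+O_\Lambda,\qquad F(U^\sharp)=G[S_{\le\Lambda'}]+O_{\Lambda'}. \tag{5.3}$$

*Proof.* We first show that the first formula implies the second. Since $U^\sharp=O_{2/5}$, we may replace $F$ by a Taylor polynomial of sufficiently high degree. Both $U^\sharp$ and $G[\sigma_{\le\Lambda}]$ are $O_{\min(\Lambda,1)}$. So replacing the one by the other in this polynomial causes an error $O_{\Lambda'}$.

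By (5.1) and (5.2), the result is $G[\tilde S]$ for a measure $\tilde S$ that agrees with $S$ on $\nu\le\Lambda'$. The part of $\tilde S$ with $\nu>\Lambda'$ contributes $O_{\Lambda'}$, since $G_\nu(\rho)\le G_\nu(1)e^{-\nu(\rho-1)}$ for $\rho\ge1$. This gives the second formula.

The first formula holds for $\Lambda=2/5$ by Proposition 3.2. Suppose that (5.3) holds for some $\Lambda$, and let $\Lambda_1\le\Lambda'$ be another admissible value. Then $F(U^\sharp)=G[S_{\le\Lambda_1}]+O_{\Lambda_1}$, and near $\rho=0$ the remainder is $O(1/\rho)$.

For $n\ge3$ we apply $R_{k_n}$. By Lemma 2.1 and (3.1), it maps the remainder to $O_{\Lambda_1}$, uniformly in $n$. Moreover

$$R_{k_n}G_\nu=\frac{G_\nu-h_{k_n}}{\nu_n^2-\nu^2},\qquad h_{k_n}=O_{\Lambda_1},$$

and only finitely many harmonics occur in $S_{\le\Lambda_1}$.

For $n=1$, the first equation in (3.4) reads

$$(-\Delta+1)U_1^\sharp=F_1-\beta^\sharp\varphi.$$

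Since $\varphi$ decays only like $G_1$, the last term must be absent for (5.3) to hold. We therefore understand this lemma, and everything that follows, on the curve

$$\Gamma=\{(\alpha,\lambda)\in\mathbb B\times\Omega^\sharp:\ \beta^\sharp(\alpha,\lambda)=0\}.$$

On $\Gamma$ we have $U_1^\sharp=R_iF_1$. If $\Lambda_1<1$, this is $O_{\Lambda_1}$ by Lemma 2.1. If $\Lambda_1>1$, write $U^\sharp_1=AG_1+V_iF_1$. The operator $V_i$ maps $O_{\Lambda_1}$ to $O_{\Lambda_1}$, and $V_iG_\nu=G_\nu/(1-\nu^2)$ for $\nu>1$.

This proves the first formula for $\Lambda_1$. Since $\Lambda'-\Lambda\ge4/5$, finitely many steps reach any admissible value. ∎

We use the following standard fact about $\Gamma$. By (3.6), it is a finite branched covering of $\Omega^\sharp$, with fibre $\alpha_1(\lambda),\dots,\alpha_r(\lambda)$ counted with multiplicity. Call a function on an open subset of $\Gamma$ *regular* if it is locally a uniform limit of restrictions of holomorphic functions of $(\alpha,\lambda)$. Symmetric polynomials in the values of regular functions on the fibre are holomorphic in $\lambda$. For restrictions this follows from the residue theorem, and it passes to uniform limits.

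### 5.3. Computing the singularity

Let $\Omega^+=\Omega^\sharp\cap\{\operatorname{Re}\lambda>0\}$. This set is connected, and on it $\nu_3^2=9-8\lambda^2$ is not real. For $(\alpha,\lambda)\in\Gamma$ with $\lambda\in\Omega^+$, choose an admissible $\Lambda$ with $\operatorname{Re}\nu_3<\Lambda'$. Define

$$\Theta(\alpha,\lambda)=\int_{\nu\le\Lambda'}\frac{dS_3(\nu)}{\nu^2-\nu_3^2}+\theta_{k_3}\Big(F_3(U^\sharp)-G[(S_3)_{\le\Lambda'}]\Big). \tag{5.4}$$

By Lemma 5.3 and (2.1), the second term is a locally uniformly convergent integral. Its truncations to bounded $\rho$ are holomorphic in $(\alpha,\lambda)$, so this term is regular. The same is true when $\lambda$ is near the imaginary axis.

The definition does not depend on $\Lambda$, because $\theta_{k_3}(G_\nu)=(\nu^2-\nu_3^2)^{-1}$ for $\nu>\operatorname{Re}\nu_3$. Hence

$$\Phi(\lambda)=\prod_{i=1}^r\Theta(\alpha_i(\lambda),\lambda)$$

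is holomorphic on $\Omega^+$.

On $\Omega^\flat\cap\Omega^\sharp$ we have $\operatorname{Re}\nu_3\le1$ by (3.1). There we can take $\Lambda=2/5$ and $\Lambda'=6/5$, which gives

$$\Theta=\theta_{k_3}\big(F_3(U^\sharp)\big). \tag{5.5}$$

**Proposition 5.4.** *$\Phi$ does not vanish identically.*

*Proof.* Near $\lambda_m$, take $\Lambda=m-1$ and $\Lambda'=m+1$. The first term in (5.4) is then

$$\sum_{3\le i\le m}A^i\int_i^{m+1}\frac{s_3^{(i)}(\nu,\lambda)}{\nu^2-\nu_3^2}\,d\nu,$$

with the sum over odd $i$. We subtract the pole at $\nu=\nu_3$, using Lemma 5.1. The $i$th integral becomes a function holomorphic near $\lambda_m$, plus

$$\frac{s_3^{(i)}(\nu_3,\lambda)}{2\nu_3}\big(\log(m+1-\nu_3)-\log(i-\nu_3)\big).$$

All these logarithms extend holomorphically from $\Omega^+$ to a neighbourhood of $\lambda_m$, except for $\log(m-\nu_3)$. Therefore

$$\Theta=H-\frac{A^mD_m}{2\nu_3}\log(m-\nu_3),$$

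where $H$ is regular on the part of $\Gamma$ over a full neighbourhood of $\lambda_m$.

It follows that $\Phi$ is a polynomial in $\log(m-\nu_3)$ whose coefficients are holomorphic near $\lambda_m$. The coefficient of the $r$th power is

$$\Big(-\frac{D_m}{2\nu_3}\Big)^r\prod_{i=1}^rA(\alpha_i,\lambda)^m.$$

By (3.6) and Lemma 5.2, it is not identically zero.

The function $\nu_3-m$ has a simple zero at $\lambda_m$, so each turn around $\lambda_m$ adds $2\pi i$ to the logarithm. If $\Phi\equiv0$, the polynomial would have infinitely many roots for each $\lambda\neq\lambda_m$ nearby. All its coefficients would then vanish, a contradiction. ∎

### 5.4. Completing the proof of Theorem 1.1

The case $g'''(0)\ge0$ is contained in Proposition 4.1. Let $g'''(0)<0$. Take $\epsilon_0$ from that proposition, decreased so that $1/\epsilon_0\geq\lambda_0$ for each of the finitely many bound states.

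Suppose that $\mathcal E_M$ accumulates at a point of $(0,\epsilon_0)$. Then for one bound state, (4.1) has infinitely many solutions $(\alpha,\lambda)$ that accumulate at a point of $\mathbb B\times\Omega^\flat$.

By (3.6), the curve $\{\beta^\flat=0\}$ is a finite branched covering of $\Omega^\flat$. It has finitely many irreducible components, and each projects onto $\Omega^\flat$. One component contains infinitely many of our solutions. Every $\theta_n$ has a non-isolated zero on this component, and so vanishes on all of it.

Consequently, for every $\lambda\in\Omega^\flat\cap\Omega^\sharp$ there is an $\alpha\in\mathbb B$ satisfying (4.1). By Lemma 3.3, $U^\flat(\alpha,\lambda)=U^\sharp(\alpha,\lambda)$. Hence $(\alpha,\lambda)\in\Gamma$, and (5.5) gives

$$\Theta(\alpha,\lambda)=\theta_3(\alpha,\lambda)=0.$$

So $\Phi$ vanishes on a nonempty open subset of $\Omega^+$, and therefore identically. This contradicts Proposition 5.4. ∎

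## References

[1] S. O. Aks, Proof that scattering implies production in quantum field theory, *J. Math. Phys.* 6 (1965), 516–532.

[2] B. Birnir, H. P. McKean and A. Weinstein, The rigidity of sine-Gordon breathers, *Comm. Pure Appl. Math.* 47 (1994), 1043–1051.

[3] I. L. Bogolyubskii and V. G. Makhankov, Lifetime of pulsating solitons in certain classical models, *JETP Lett.* 24 (1976), 12–14.

[4] J. Denzler, Nonpersistence of breather families for the perturbed sine Gordon equation, *Comm. Math. Phys.* 158 (1993), 397–430.

[5] G. Fodor, P. Forgács, Z. Horváth and Á. Lukács, Small amplitude quasibreathers and oscillons, *Phys. Rev. D* 78 (2008), 025003.

[6] G. Fodor, P. Forgács, Z. Horváth and M. Mezei, Radiation of scalar oscillons in 2 and 3 dimensions, *Phys. Lett. B* 674 (2009), 319–324.

[7] M. Gleiser, Pseudostable bubbles, *Phys. Rev. D* 49 (1994), 2978–2981.

[8] O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng, On small breathers of nonlinear Klein–Gordon equations via exponentially small homoclinic splitting, *Invent. Math.* 240 (2025), 661–777.

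[9] S. Kichenassamy, Breather solutions of the nonlinear wave equation, *Comm. Pure Appl. Math.* 44 (1991), 789–818.

[10] M. Kowalczyk and Y. Martel, Asymptotic analysis of breathers of the $\phi^4$ equation near the constant solution, arXiv:2612.39696.

[11] H. Lehmann, Über Eigenschaften von Ausbreitungsfunktionen und Renormierungskonstanten quantisierter Felder, *Nuovo Cimento* 11 (1954), 342–357.

[12] R. Mandel, A uniqueness result for the sine-Gordon breather, arXiv:2102.01369.

[13] D. Scheider, Breather solutions of the cubic Klein–Gordon equation, *Nonlinearity* 33 (2020), 7140–7166.

[14] H. Segur and M. D. Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, *Phys. Rev. Lett.* 58 (1987), 747–750.

[15] W. A. Strauss, Existence of solitary waves in higher dimensions, *Comm. Math. Phys.* 55 (1977), 149–162.

## Appendix A. Derivation of the product formula (5.1)

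The formula is classical, and we include the computation to fix the constants. For $d=3$ it follows from $G_\nu=e^{-\nu\rho}/(4\pi\rho)$ and

$$\int_{a+a'}^\infty e^{-\nu\rho}\,d\nu=\rho^{-1}e^{-(a+a')\rho}.$$

For $d=2$, the Fourier transform of $G_\nu$ is $(|\xi|^2+\nu^2)^{-1}$. By the Feynman parametrization, the transform of $G_aG_{a'}$ is

$$\frac1{4\pi}\int_0^1\frac{dy}{y(1-y)}\,\frac1{|\xi|^2+\nu(y)^2},\qquad \nu(y)^2=\frac{a^2}{1-y}+\frac{a'^2}{y}.$$

Each value $\nu>a+a'$ is attained at exactly two points $y$. At both of them,

$$\Big|\frac{dy}{d(\nu^2)}\Big|=\frac{y(1-y)}{\sqrt{(\nu^2-(a+a')^2)(\nu^2-(a-a')^2)}}.$$

Changing the variable of integration from $y$ to $\nu$ gives (5.1).
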